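\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\e}{\epsilon}
\newcommand{\ex}{\mathbf{e}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\bigabs}[1]{\big\lvert#1\big\rvert}
\newcommand{\biggabs}[1]{\bigg\lvert#1\bigg\rvert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Asymptotic difference sets]{Asymptotic difference sets exist in all abelian groups\\ and at all densities}
\author{Claude}
\date{Autonomous unpublished manuscript}


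\begin{abstract}
A $k$-subset of an abelian group of order $N$ is a difference set precisely when all of its nontrivial character sums have squared magnitude $k(N-k)/(N-1)$. Such sets are rare, and many arithmetic obstructions to their existence are known. We show that no obstruction survives asymptotically. Whenever $k/N$ is bounded away from $0$ and $1$, every abelian group of order $N$ has a $k$-subset all of whose nontrivial character sums attain this value up to a factor $1+o(1)$. In particular, the largest periodic merit factor of a binary function on an abelian group tends to infinity with the order of the group, whatever its structure. At density $1/2$, results of this kind were known for cyclic groups, through the recent construction of ultraflat Littlewood polynomials, and for elementary abelian $2$-groups, through Schmidt's proof of the Patterson-Wiedemann conjecture.
\end{abstract}

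\maketitle

\section{Introduction}

Design theory, harmonic analysis, and the study of sequences with small correlation all lead to the question of how flat the Fourier transform of a subset of a finite abelian group can be.

Let $G$ be an abelian group of order $N$, written additively. For a function $f:G\to\C$, a subset $D$ of $G$, and a character $\chi$ of $G$, write
\[
\widehat f(\chi)=\sum_{x\in G}f(x)\overline{\chi(x)}\quad\text{and}\quad\chi(D)=\sum_{x\in D}\chi(x).
\]
If $\abs{D}=k$, then by Parseval's identity the mean of $\abs{\chi(D)}^2$ over the nontrivial characters is
\begin{equation}
\frac{k(N-k)}{N-1}.   \label{eqn:parseval}
\end{equation}
All of the numbers $\abs{\chi(D)}^2$ equal their mean exactly when $D$ is a \emph{difference set}, that is, when $\abs{(D+u)\cap D}$ takes the same value $\lambda=k(k-1)/(N-1)$ for all nonzero $u\in G$.

For a function $f:G\to\{-1,1\}$, flatness is commonly measured by the \emph{periodic merit factor}
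\[
F(f)=\frac{N^2}{\sum_{u\ne0}\big(\sum_{x}f(x)f(x+u)\big)^2}.
\]
It is infinite for the functions that correspond to Menon-Hadamard difference sets. Its aperiodic counterpart measures the $L^4$ norm of a Littlewood polynomial on the unit circle. For a long time the best constructions for the aperiodic problem started from difference sets or from sets close to them; see Jensen, Jensen, and H{\o}holdt~\cite{JenJenHoh1991}, Jedwab, Katz, and Schmidt~\cite{JedKatSch2013}, and G\"unther and Schmidt~\cite{GunSch2017}. The raw material for these constructions comes from a short list of algebraic families, which exist only for special groups and special densities.

Indeed, most groups and most values of $k$ admit no difference set (see~\cite[Chapter~VI]{BetJunLen1999} for background). The number $\lambda$ must be an integer, and the Bruck-Ryser-Chowla conditions must hold. The structure of the group matters as well. For example, Turyn~\cite{Tur1965} showed that a Menon-Hadamard difference set in an abelian group of order $4^{d+1}$ forces the exponent to be at most $2^{d+2}$, and a recent preprint~\cite{OAIcirc} excludes such sets in all cyclic groups of order greater than $4$. One may ask whether these obstructions reflect a real lack of flatness, or only prevent exact equality. Two important cases of this question have been answered, both for density $1/2$.
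\begin{enumerate}[(A)]
\item For $G=\F_2^n$ with $n$ odd, Schmidt~\cite{Sch2019} found $f:G\to\{-1,1\}$ with $\abs{\widehat f}\le(1+o(1))\sqrt N$. This proved a conjecture of Patterson and Wiedemann~\cite{PatWie1983} on the covering radius of Reed-Muller codes.
\item For cyclic $G$, functions $f:G\to\{-1,1\}$ with $\abs{\widehat f}=(1+o(1))\sqrt N$ are obtained by evaluating at roots of unity the ultraflat Littlewood polynomials recently constructed by OpenAI~\cite{OAImax},~\cite{OAIultra}. That work also shows that the aperiodic merit factor is unbounded.
\end{enumerate}

In this paper we answer the question for all finite abelian groups and all fixed densities (see Theorem~\ref{thm:main}). The conclusion is that difference sets always exist asymptotically, much as designs always exist asymptotically by R\"odl's theorem~\cite{Rod1985}. To our knowledge the result is new at density $1/2$ for groups such as $(\Z/3\Z)^n$ and $(\Z/6\Z)^n$ with $n$ odd. At a general density it appears to be new even for groups of prime order and for $\F_2^n$.

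Some comments on the proof and on its sources follow. The plan is that of~\cite{OAImax}. One builds a nearly two-valued function on an auxiliary group, adjusts its Fourier coefficients by quadratic phases, packs copies of its spectrum using a hypergraph matching theorem, and rounds by discrepancy theory. The adjustment in~\cite{OAImax} uses real curvatures, which are unavailable in a group of bounded exponent. For such groups we construct a different auxiliary function, by a martingale on a tree, whose Fourier coefficients can be made exactly equal in magnitude. For groups of large exponent we extend the construction of~\cite{OAImax} to boxes of several dimensions twisted by an arbitrary finite group. The estimates there have to be uniform in that group, since it may be far larger than every cyclic subgroup of $G$. In both cases we place functions with disjoint spectra on the cosets of a subgroup, an idea that goes back to McFarland~\cite{McF1973} and Dillon~\cite{Dil1985} (see also~\cite{DavJed1997}).

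\section{Results}

Our main result is the following.
\begin{theorem}
\label{thm:main}
For every $\e>0$ there exists $N_0$ with the following property. Let $G$ be an abelian group of order $N\ge N_0$ and let $k$ be an integer satisfying $\e N\le k\le(1-\e)N$. Then $G$ has a $k$-subset $D$ such that
\[
(1-\e)\,\frac{k(N-k)}{N-1}\le\abs{\chi(D)}^2\le(1+\e)\,\frac{k(N-k)}{N-1}
\]
for every nontrivial character $\chi$ of $G$.
\end{theorem}

By~\eqref{eqn:parseval}, both bounds are asymptotically best possible for every group. The number $N_0$ depends on neither the rank nor the exponent of $G$.

Some restriction on $k$ is necessary. Every $k$-subset satisfies $\sum_\chi\abs{\chi(D)}^4\ge N(2k^2-k)$, so the conclusion fails when $k\to\infty$ and $k=o(\sqrt N)$. Our proof does not reach densities as small as $N^{-c}$, and it gives no useful bound for $N_0$. In particular, it says nothing about the rate of growth of merit factors.

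We next record three consequences. The first concerns density $1/2$. Take for $k$ an integer nearest to $(N-\sqrt N)/2$ and put $f=1-2\cdot\1_D$, where $\1_D$ is the $\{0,1\}$-valued indicator function of $D$. Then $\widehat f$ equals $\sqrt N+O(1)$ at the trivial character. Since $N^2/F(f)$ is the mean of $(\abs{\widehat f(\chi)}^2-N)^2$, we obtain the following, which contains (A) and the statement about cyclic groups in (B).
\begin{corollary}
\label{cor:hadamard}
Let $G$ run through any sequence of abelian groups whose orders $N$ tend to infinity. Then there are functions $f:G\to\{-1,1\}$ such that $\abs{\widehat f(\chi)}=(1+o(1))\sqrt N$, uniformly over all characters $\chi$. Consequently $F(f)\to\infty$, and the $\pm1$ matrices $(f(x-y))_{x,y\in G}$ have condition number $1+o(1)$.
\end{corollary}

The second consequence concerns differences. For every $k$-subset $D$, Parseval's identity gives
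\[
\sum_{u\ne0}\big(\abs{(D+u)\cap D}-\lambda\big)^2=\frac1N\sum_{\chi\ne\chi_0}\bigg(\abs{\chi(D)}^2-\frac{k(N-k)}{N-1}\bigg)^2,
\]
where $\chi_0$ is the trivial character. For a random set of fixed density this quantity has order $N^2$. Its smallness is the type of hypothesis that is verified for certain unions of cyclotomic classes in~\cite[Section~2]{GunSch2017}.
\begin{corollary}
\label{cor:differences}
Let $G$ be as in Corollary~\ref{cor:hadamard} and suppose that $k/N\to\rho\in(0,1)$. Then $G$ has a $k$-subset $D$ such that
\[
\sum_{u\ne0}\big(\abs{(D+u)\cap D}-\lambda\big)^2=o(N^2).
\]
\end{corollary}

Finally, the nontrivial singular values of the Cayley digraph of $G$ with connection set $D$ are the numbers $\abs{\chi(D)}$. We therefore determine the optimal spectral expansion of dense abelian Cayley digraphs.
\begin{corollary}
\label{cor:expander}
Let $G$ and $k$ be as in Corollary~\ref{cor:differences}. Then
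\[
\min_{\abs{D}=k}\;\max_{\chi\ne\chi_0}\;\abs{\chi(D)}=(1+o(1))\sqrt{\rho(1-\rho)N}.
\]
\end{corollary}

In Section~\ref{sec:reduction} we reduce Theorem~\ref{thm:main} to a statement about real-valued functions. After collecting some tools in Section~\ref{sec:background}, we prove this statement for groups of bounded exponent in Section~\ref{sec:bounded} and for groups of large exponent in Section~\ref{sec:large}.

\section{Reduction to real-valued functions}
\label{sec:reduction}

For $\rho\in(0,1)$ we write, throughout the paper,
\[
I=[-\rho,1-\rho]\quad\text{and}\quad\sigma=\rho(1-\rho).
\]
We shall deduce Theorem~\ref{thm:main} from the following result.
\begin{proposition}
\label{pro:relaxed}
Let $\rho,\delta\in(0,1)$. For every abelian group $G$ of sufficiently large order $N$, there is a function $X:G\to I$ such that
\begin{equation}
\max_\chi\,\abs{\widehat X(\chi)}^2\le(1+\delta)\sigma N\quad\text{and}\quad\sum_{x\in G}X(x)^2\ge(1-\delta)\sigma N.   \label{eqn:relaxed}
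\end{equation}
\end{proposition}

We need Spencer's theorem~\cite[Theorem~7]{Spe1985}: if $A$ is an $M\times n$ matrix with entries in $[-1,1]$ and $n\le M$, then some $v\in\{-1,1\}^n$ satisfies $\norm{Av}_\infty=O(\sqrt{n\log(2M/n)})$, with an absolute implied constant. In particular, this bound is $O((nM)^{1/4})$. The next lemma is a matrix version of the rounding lemma of~\cite{OAImax}, and its proof uses the binary rounding of Lov\'asz, Spencer, and Vesztergombi~\cite{LovSpeVes1986}.
\begin{lemma}
\label{lem:rounding}
Let $A$ be an $M\times n$ matrix with entries in $[-1,1]$, where $n\le M$. Let $z\in[0,1]^n$ and put $\Delta=\sum_i\min(z_i,1-z_i)$. Then some $x\in\{0,1\}^n$ satisfies $\norm{A(x-z)}_\infty=O((\Delta M)^{1/4})$, with an absolute implied constant.
\end{lemma}
\begin{proof}
Replacing $z_i$ by $1-z_i$ and negating the corresponding column where necessary, we may assume that $\sum_iz_i=\Delta$. By approximation from below, we may also assume that the $z_i$ are dyadic rationals.

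Suppose that we have a vector in $[0,1]^n$ with sum at most $\Delta$ whose entries are multiples of $2^{-j}$, where $j\ge1$. At most $2^j\Delta$ of its entries are odd multiples of $2^{-j}$. Apply Spencer's theorem to the corresponding columns to obtain a sign vector $v$, and negate $v$ if its sum is positive. Adding $2^{-j}v$ to these entries gives a vector in $[0,1]^n$ with sum at most $\Delta$ whose entries are multiples of $2^{-j+1}$. Its image under $A$ has moved by $O(2^{-j}(2^j\Delta M)^{1/4})$ in the maximum norm. Repeat this down to $j=1$ and sum over $j$.
\end{proof}

The lemma is used twice, first on the Fourier coefficients and then on the values of $X$.
\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the theorem fails for some $\e$, then it fails for a sequence of pairs $(G,k)$ with $N\to\infty$ and $k/N\to\rho\in(0,1)$. Apply Proposition~\ref{pro:relaxed} with $\delta$ tending to zero sufficiently slowly, and put $B=\sqrt{(1+\delta)\sigma N}$.

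Let $\mathcal R$ contain one character from each set $\{\chi,\overline\chi\}$ with $\chi\ne\chi_0$. For $\chi\in\mathcal R$, write $\widehat X(\chi)=Bu_\chi t_\chi$, where $t_\chi\in[0,1]$ and $\abs{u_\chi}=1$, and where $u_\chi$ is real if $\chi$ is real. Parseval's identity and~\eqref{eqn:relaxed} give
\[
\sum_{\chi\in\mathcal R}(1-t_\chi)\le\sum_{\chi\in\mathcal R}(1-t_\chi^2)=o(N).
\]
Given signs $s_\chi\in\{-1,1\}$, let $Y$ be the real-valued function with $\widehat Y(\chi_0)=0$ and $\widehat Y(\chi)=Bu_\chi s_\chi$ for $\chi\in\mathcal R$. Then
\[
Y(x)-X(x)=-\frac{\widehat X(\chi_0)}{N}+\frac BN\sum_{\chi\in\mathcal R}m_\chi\operatorname{Re}(u_\chi\chi(x))\,(s_\chi-t_\chi),
\]
where $m_\chi$ is $1$ for real $\chi$ and $2$ otherwise. By Lemma~\ref{lem:rounding} with $z_\chi=(1+t_\chi)/2$, we can choose the signs so that $\max_x\abs{Y(x)-X(x)}=o(1)$.

Hence, for some $\eta=o(1)$, the function $Z=k/N+(1-\eta)Y$ takes values in $[0,1]$. It has sum $k$ and satisfies $\abs{\widehat Z(\chi)}=(1-\eta)B$ for all $\chi\ne\chi_0$. Therefore
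\[
\sum_{x\in G}Z(x)(1-Z(x))=k-\frac{k^2}{N}-\frac{N-1}{N}(1-\eta)^2B^2=o(N).
\]
Now apply Lemma~\ref{lem:rounding} to $Z$ and to the $2N\times N$ matrix whose rows are the real and imaginary parts of the characters. We obtain a set $D'$ such that
\[
\max_\chi\,\bigabs{\widehat{\1_{D'}}(\chi)-\widehat Z(\chi)}=o(\sqrt N).
\]
In particular, $\abs{D'}=k+o(\sqrt N)$. Adding or removing $o(\sqrt N)$ elements gives a $k$-subset $D$ with $\abs{\chi(D)}=(1+o(1))\sqrt{\sigma N}$, uniformly for $\chi\ne\chi_0$. This is a contradiction.
\end{proof}

If Proposition~\ref{pro:relaxed} were false, then it would fail for a sequence of groups with $N\to\infty$ whose exponents either are bounded or tend to infinity. It is therefore enough to construct $X$, in each of these two cases, for all groups in some subsequence.

\section{Some background on matchings and quadratic sums}
\label{sec:background}

Write $\T=\R/\Z$ and $\ex(t)=e^{2\pi it}$. For an abelian group $U$, we identify its characters with the elements of the additive group $U^*=\Hom(U,\T)$. On auxiliary compact groups, expectations, $L^2$ norms, and Fourier coefficients are taken with respect to the uniform probability measure. The \emph{spectrum} of a function is the set of characters at which its Fourier coefficient is nonzero.

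We require the theorem of Frankl and R\"odl~\cite{FraRod1985} and Pippenger in the following fractional form, due to Kahn~\cite[Theorem~1.2]{Kah1996}. Repeated edges are allowed, since their weights can be added.
\begin{lemma}
\label{lem:matching}
For every positive integer $r$ and every $\eta>0$, there exists $\gamma>0$ such that the following holds. Suppose that the edges of a finite $r$-uniform hypergraph carry nonnegative weights of total $W$. Suppose also that the edges through any vertex have total weight at most $1$, and that the edges through any two distinct vertices have total weight at most $\gamma$. Then there are at least $(1-\eta)W$ pairwise disjoint edges.
\end{lemma}

To verify the hypotheses we use a simple observation. For $a\in\Z^n$ and $\alpha\in Y^n$, where $Y$ is an abelian group, write $a\cdot\alpha=\sum_ia_i\alpha_i$.
\begin{lemma}
\label{lem:uniform}
Let $Y$ be a finite abelian group and let $\alpha$ be uniformly distributed in $Y^n$. Let $a,c\in\Z^n$ and suppose that, for some $i$, multiplication by $a_i$ is a bijection of $Y$ and $c_i=0$. Let $b=\kappa a+c$ with $\kappa\in\Z$. Then $a\cdot\alpha$ is uniformly distributed in $Y$. Given $a\cdot\alpha$, the element $b\cdot\alpha$ is uniformly distributed in a coset of $dY$, where $d$ is the greatest common divisor of the entries of $c$.
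\end{lemma}
\begin{proof}
The element $a\cdot\alpha$ and the elements $\alpha_j$ with $j\ne i$ are independent and uniformly distributed.
\end{proof}

The next lemma is a standard stationary phase estimate (compare~\cite[Section~2]{BomBou2009} and~\cite{OAImax}).
\begin{lemma}
\label{lem:chirp}
Let $g:\R\to[0,1]$ be smooth with compact support in $(-\frac12,\frac12)$, and let $\beta$ be real with $0<\abs{\beta}<1$. Then, as $M\to\infty$, uniformly for $\abs{\theta}\le\frac12$,
\[
\biggabs{\sum_{n\in\Z}g\Big(\frac nM\Big)\,\ex\Big(\frac{\beta n^2}{2M}-\theta n\Big)}=\sqrt{\frac{M}{\abs{\beta}}}\,\big(g(\theta/\beta)+o(1)\big).
\]
\end{lemma}
\begin{proof}
By Poisson summation, the sum equals
\[
M\sum_{j\in\Z}\int g(x)\,\ex\big(M(\beta x^2/2-(\theta+j)x)\big)\,dx.
\]
For $j\ne0$ we have $\abs{\beta x-\theta-j}\ge(1-\abs{\beta})\abs{j}/2$ on the support of $g$. Two integrations by parts show that these terms contribute $O(1/M)$ in total. For $j=0$, complete the square and use the Fourier transform of $\ex(M\beta x^2/2)$. This shows that the integral has magnitude
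\[
\abs{M\beta}^{-1/2}\,\biggabs{\int\widehat g(\xi)\,\ex\Big(\frac{\xi\theta}{\beta}-\frac{\xi^2}{2M\beta}\Big)\,d\xi}=\abs{M\beta}^{-1/2}\big(g(\theta/\beta)+O(1/M)\big),
\]
where $\widehat g$ is the Fourier transform of $g$ on the real line.
\end{proof}

Finally, put $s(x)=(x+\rho)(1-\rho-x)$. If $x$ is an interior point of $I$, then $s(x)$ is positive and smaller than the distance from $x$ to either endpoint of $I$. Every random variable $Z$ with values in $I$ and mean zero satisfies
\begin{equation}
\EE\,s(Z)=\sigma-\EE Z^2,\quad\text{and so}\quad\EE Z^2\le\sigma\quad\text{and}\quad\EE\,s(Z)^2\ge(\sigma-\EE Z^2)^2.   \label{eqn:slack}
\end{equation}
We shall combine this with the fact that a sequence $\mu_j\le\sigma$ satisfying $\mu_{j+1}\ge\mu_j+c(\sigma-\mu_j)^2$ for a constant $c>0$ converges to $\sigma$.

\section{Groups of bounded exponent}
\label{sec:bounded}

In this section we prove Proposition~\ref{pro:relaxed} for groups of bounded exponent. Let $E\ge2$ be an integer, let $\Gamma=\Z/E\Z$, and let $K$ be the group of units of $\Gamma$. We index the characters of $\Gamma^n$ by $a\in\Gamma^n$, so that $a$ corresponds to $y\mapsto\ex(a\cdot y/E)$. The main step is the construction of a nearly two-valued function whose nonzero Fourier coefficients all have the same prescribed magnitude.
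\begin{proposition}
\label{pro:plateau}
Let $p$ be a prime divisor of $E$ and let $\nu>0$ and $\delta>0$ be real. For every sufficiently large integer $t$, there exist $n$ and a function $\Phi:\Gamma^n\to I$ with spectrum $A$ such that the following hold.
\begin{enumerate}[(i)]
\item The Fourier coefficient of $\Phi$ at each $a\in A$ has magnitude $\nu p^{-t}$.
\item The set $A$ is invariant under multiplication by $K$, and each of its elements has an entry in $K$.
\item $(1-\delta/2)\sigma\le\norm{\Phi}_2^2\le\sigma$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first construct a function whose nonzero coefficients have magnitudes in $\nu p^\Z$. The Ramanujan sum
\[
c(b)=\sum_{\kappa\in K}\ex(\kappa b/E)
\]
is a real function on $\Gamma$ with mean zero and mean square $\abs{K}$, and it is bounded in magnitude by $\abs{K}$. We assign a number $f(v)$ to each finite word $v$ over $\Gamma$, starting with $0$ for the empty word. If $v$ has length $j$, let $t_v$ be the largest element of $\nu E^jp^\Z$ satisfying $\abs{K}\,t_v\le s(f(v))$, and put
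\[
f(vb)=f(v)+t_v\,c(b)\quad\text{for $b\in\Gamma$}.
\]
By induction, all values $f(v)$ lie in the interior of $I$, and their mean over the words of each length is zero. Let $\mu_j$ be the mean of $f(v)^2$ over the words of length $j$. Since $t_v>s(f(v))/(p\abs{K})$, we find from~\eqref{eqn:slack} that
\[
\mu_{j+1}\ge\mu_j+\frac{(\sigma-\mu_j)^2}{p^2\abs{K}}.
\]
Fix $P$ with $\mu_P\ge(1-\delta/2)\sigma$.

Introduce one variable $y_v\in\Gamma$ for each of the $m$ words $v$ of length less than $P$. A point $y\in\Gamma^m$ determines a word of length $P$: start with the empty word and repeatedly append to the current word $v$ the letter $y_v$. This word is uniformly distributed if $y$ is. Let $\Phi_0(y)$ be the value of $f$ at this word, so that $\norm{\Phi_0}_2^2=\mu_P$. Explicitly,
\[
\Phi_0(y)=\sum_{j=0}^{P-1}\;\sum_{v=b_1\cdots b_j}t_v\,c(y_v)\prod_{i=1}^j\1[y_{b_1\cdots b_{i-1}}=b_i].
\]
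The term belonging to a word $v$ of length $j$ has spectrum
\[
A_v=\{a\in\Gamma^m:\text{$a_v\in K$, and $a_w=0$ unless $w$ is a prefix of $v$}\},
\]
and its coefficients on $A_v$ all have magnitude $t_vE^{-j}\in\nu p^\Z$.

For $a\in A_v$, let $\bar a\in\F_p^m$ be the reduction of $a$ modulo $p$, and let $\ell(a)$ be the line spanned by $\bar a$. This line determines $v$, because $v$ is the longest word with $\bar a_v\ne0$. Hence the sets $A_v$ are disjoint, their union $A_0$ is the spectrum of $\Phi_0$, and the magnitude of the coefficient at $a\in A_0$ depends only on $\ell(a)$. Write it as $\nu p^{-h_{\ell(a)}}$.

We now equalise these magnitudes. Let $\mathcal L$ consist of the lines $\ell(a)$ with $a\in A_0$, together with the zero subspace. Fix an integer $h$ so large that $k_\ell=h+h_\ell$ is at least $m$ for every line $\ell\in\mathcal L$. For the zero subspace, let $k_0\ge m$ be an integer to be chosen later. For each $\ell\in\mathcal L$, choose an $\F_p$-linear map $\Lambda_\ell:\F_p^m\to\F_{p^{k_\ell}}$ with kernel $\ell$, and put $W=\prod_{\ell\in\mathcal L}(\F_{p^{k_\ell}})^2$. For $w=(w_\ell,w'_\ell)_\ell\in W$, define $Q(w)\in\F_p^m$ by
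\[
z\cdot Q(w)=\sum_{\ell\in\mathcal L}\Tr\big(\Lambda_\ell(z)\,w_\ell w'_\ell\big)\quad\text{for all $z\in\F_p^m$},
\]
where $\Tr$ denotes the trace to $\F_p$. Define $\Phi:\Gamma^m\times W\to I$ by
\[
\Phi(y,w)=\Phi_0\big(y+(E/p)\,Q(w)\big).
\]
Then $\Phi$ has the same distribution of values as $\Phi_0$, which gives (iii).

In passing from $\Phi_0$ to $\Phi$, the character $a$ of $\Gamma^m$ is multiplied by
\[
\prod_{\ell\in\mathcal L}\ex\big(\Tr(\Lambda_\ell(\bar a)\,w_\ell w'_\ell)/p\big).
\]
The factor with $\ell=\ell(a)$ equals $1$. For every other $\ell$ we have $\Lambda_\ell(\bar a)\ne0$, so that all Fourier coefficients of the corresponding factor on $(\F_{p^{k_\ell}})^2$ have magnitude $p^{-k_\ell}$. Thus the spectrum of $\Phi$ consists of the pairs $(a,\xi)$, where $a\in A_0$ and $\xi$ is a character of $W$ that is trivial on the factor indexed by $\ell(a)$. The coefficient at such a pair has magnitude
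\[
\nu p^{-h_{\ell(a)}}\prod_{\ell\ne\ell(a)}p^{-k_\ell}=\nu p^{h}\prod_{\ell\in\mathcal L}p^{-k_\ell},
\]
which does not depend on the pair. For every sufficiently large $t$, we can choose $k_0$ to make it equal to $\nu p^{-t}$. Finally, $W$ is a quotient of a power of $\Gamma$, so we may regard $\Phi$ as a function on some $\Gamma^n$. Then (i) and (ii) hold.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:relaxed} for bounded exponent]
After passing to a subsequence, we have
\[
G=G_0\times\prod_{q\in\mathcal Q}(\Z/q\Z)^{2m_q},
\]
where $G_0$ is a fixed group, $\mathcal Q$ is a fixed nonempty finite set of prime powers, and $m_q\to\infty$ for each $q\in\mathcal Q$. Let $E$ be the least common multiple of the elements of $\mathcal Q$. Fix $q_0\in\mathcal Q$ and let $p$ be the prime dividing $q_0$. Apply Proposition~\ref{pro:plateau} with $\nu=\sqrt{\sigma\abs{G_0}}$ and $p^t=q_0^j$ for a fixed large $j$. The resulting function $\Phi$ does not depend on $N$.

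For large $N$, the group $G$ has a subgroup
\[
U\cong(\Z/q_0\Z)^j\times\prod_{q\in\mathcal Q}(\Z/q\Z)^{m_q}.
\]
The common magnitude of the nonzero coefficients of $\Phi$ is then $\nu q_0^{-j}=\sqrt{\sigma N}/\abs{U}$. Since $\norm{\Phi}_2^2\le\sigma$, Parseval's identity gives
\begin{equation}
\abs{A}\le\abs{U}^2/N.   \label{eqn:size_A}
\end{equation}
Let $\tau$ be the maximum of $1/\abs{dU^*}$ over the proper divisors $d$ of $E$. Each such $d$ fails to be divisible by some $q\in\mathcal Q$, and so $\tau\to0$.

Let $\alpha$ be uniformly distributed in $(U^*)^n$. By (ii) and Lemma~\ref{lem:uniform}, the element $a\cdot\alpha$ is uniformly distributed for each $a\in A$, and so has order $E$ with probability $1-O(\tau)$. Now let $a,b\in A$ with $b\notin Ka$. Then $b$ is not a multiple of $a$ in $\Gamma^n$, because $b$ has an entry in $K$. Hence Lemma~\ref{lem:uniform} shows that, given $a\cdot\alpha$, the element $b\cdot\alpha$ takes each value with probability at most $\tau$. Call $\alpha$ \emph{good} if the elements $a\cdot\alpha$ with $a\in A$ are distinct and have order $E$. It follows that $\alpha$ is good with probability $1-O(\tau)$.

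Form a hypergraph whose vertices are the $K$-orbits of elements of order $E$ in $U^*$. Each good $\alpha$ gives an edge, consisting of the $\abs{A}/\abs{K}$ orbits that make up $\{a\cdot\alpha:a\in A\}$. Give this edge the weight $1/(\abs{A}\,\abs{U}^{n-1})$. By the preceding paragraph, the weight through a vertex is at most $1$, the weight through two distinct vertices is $O(\tau)$, and the total weight is $(1-O(\tau))\abs{U}/\abs{A}$. By Lemma~\ref{lem:matching} and~\eqref{eqn:size_A}, there are good $\alpha_1,\dots,\alpha_H$ with
\[
(1-o(1))N/\abs{U}\le H\le N/\abs{U}
\]
such that the characters $a_{}\cdot\alpha_h$, for $a\in A$ and $1\le h\le H$, are all distinct.

Since the characters of $U$ take values in $E^{-1}\Z/\Z\cong\Gamma$, each $\alpha_h$ defines a homomorphism from $U$ to $\Gamma^n$. Choose distinct cosets $x_1+U,\dots,x_H+U$ of $U$ in $G$, put
\[
X(x_h+u)=\Phi(\alpha_h(u))\quad\text{for $u\in U$},
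\]
and let $X$ vanish on the remaining cosets. The $h$-th coset contributes to $\widehat X(\chi)$ only if the restriction of $\chi$ to $U$ equals $a\cdot\alpha_h$ for some $a\in A$. In that case the contribution has magnitude $\sqrt{\sigma N}$. Hence $\abs{\widehat X(\chi)}^2\le\sigma N$ for all $\chi$. Moreover, Parseval's identity on $U$ gives
\[
\sum_{x\in G}X(x)^2=H\,\abs{U}\,\norm{\Phi}_2^2\ge(1-\delta/2-o(1))\sigma N.
\]
This proves~\eqref{eqn:relaxed} for large $N$.
\end{proof}

\section{Groups of large exponent}
\label{sec:large}

In this section we prove Proposition~\ref{pro:relaxed} for groups whose exponents tend to infinity. We begin by splitting off a part of rank at most two, leaving a part of square order about which nothing is assumed.
\begin{lemma}
\label{lem:subgroup}
After passing to a subsequence, $G$ has a subgroup $C_1\times C_2\times U$ of index $\abs{U}$ with the following properties. The groups $C_1$ and $C_2$ are cyclic, $\abs{C_1}\to\infty$, and either $C_2$ is always trivial or $\abs{C_2}\to\infty$.
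\end{lemma}
\begin{proof}
For each prime $p$ dividing $N$, write the Sylow $p$-subgroup as $G_p=Z_p\times H_p$, where $Z_p$ is cyclic of largest possible order. If $\abs{H_p}$ is a square, put $C^{(p)}=Z_p$ and let $U_p$ be a subgroup of $H_p$ of order $\sqrt{\abs{H_p}}$. Otherwise put $C^{(p)}=pZ_p$ and let $U_p$ be a subgroup of $H_p$ of order $\sqrt{p\abs{H_p}}$. In both cases $\abs{G_p}=\abs{C^{(p)}}\,\abs{U_p}^2$. Put $C_1=\prod_pC^{(p)}$ and $U=\prod_pU_p$. If $\abs{C_1}$ is unbounded, we pass to a subsequence and take $C_2$ to be trivial.

Suppose that $\abs{C_1}$ is bounded. Since $\abs{Z_p}\le p\abs{C^{(p)}}$ and the exponent tends to infinity, so does the largest prime divisor $p$ of $N$. For large $N$ the group $C^{(p)}$ is then trivial, which forces $G_p\cong\F_p^{2j}$ for some $j\ge1$. Choose a subgroup $\F_p\times\F_p\times\F_p^{j-1}$ of $G_p$. Adjoin its first factor to $C_1$, take its second factor as $C_2$, and use its third factor in place of $U_p$.
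\end{proof}

The recursion and the choice of curvatures in the next lemma are taken from~\cite{OAImax}, with the interval $[-1,1]$ replaced by $I$.
\begin{lemma}
\label{lem:torus}
Let $\delta\in(0,1)$. There exist a trigonometric polynomial $\Phi:\T^m\to I$ with spectrum $A=\{\pm a_1,\dots,\pm a_r\}$, where $r\ge2$, and vectors $b_1,\dots,b_r\in\R^m$ such that the following hold.
\begin{enumerate}[(i)]
\item The vectors $a_i\in\Z^m$ are pairwise nonparallel, and each has an entry $\pm1$.
\item $\norm{\Phi}_2^2\ge(1-\delta/3)\sigma$.
\item The numbers $\Delta_a=\prod_{j=1}^r\abs{a\cdot b_j}$ satisfy $\sum_{a\in A}\Delta_a<1$, and the coefficient $\phi_a$ of $\Phi$ at $a\in A$ satisfies $\abs{\phi_a}^2\le(1+\delta/2)\sigma\Delta_a$.
\item The numbers $a\cdot b_1$ with $a\in A$ are distinct.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\Phi_0=0$ and $\Phi_j=\Phi_{j-1}+s(\Phi_{j-1})\cos(2\pi y_j)$. Then $\Phi_j$ is a trigonometric polynomial in $y_1,\dots,y_j$ with values in the interior of $I$ and mean zero. By~\eqref{eqn:slack},
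\[
\norm{\Phi_j}_2^2\ge\norm{\Phi_{j-1}}_2^2+\tfrac12\big(\sigma-\norm{\Phi_{j-1}}_2^2\big)^2.
\]
Hence $\Phi=\Phi_m$ satisfies (ii) for some $m\ge2$. The last nonzero entry of each vector in its spectrum is $\pm1$, which gives (i). The spectrum contains the first two standard basis vectors, and so $r\ge2$.

Put $w_i=\abs{\phi_{a_i}}^2/((1+\delta/4)\sigma)$, so that $2\sum_iw_i<1$. By (i), we can choose $u_j\in\R^m$ orthogonal to $a_j$ but to no other $a_i$. Choose $v_j\in\R^m$ with
\[
a_j\cdot v_j=w_j\prod_{l\ne j}\abs{a_j\cdot u_l}^{-1},
\]
and put $b_j=u_j+\tau v_j$. Then $\Delta_{a_i}/\tau\to w_i$ as $\tau\to0^+$, for each $i$. Fixing a small $\tau$ and replacing $b_1$ by $b_1/\tau$ gives (iii) with strict inequalities. A small perturbation of $b_1$ then gives (iv).
\end{proof}

Next we pack the frequency boxes. The case of intervals in a circle is the signed interval packing lemma of~\cite{OAImax}, from which we borrow the idea of shifting a pattern at random in each cell. For us it is essential that $J$ does not depend on $V$.
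\begin{lemma}
\label{lem:boxes}
Let $a_1,\dots,a_r\in\Z^m$ satisfy Lemma~\ref{lem:torus}~(i), and let $\beta_{ij}$, for $1\le i,j\le r$, be positive reals with $\sum_i\prod_j\beta_{ij}<1/2$. Then there are arbitrarily large integers $J$ with the following property. For every finite abelian group $V$, there are $\alpha_1,\dots,\alpha_H\in(V\times\T^r)^m$, where $H=\abs{V}J^r$, such that the $2rH$ boxes
\[
\pm\,a_i\cdot\alpha_h+\bigg(\{0\}\times\prod_{j=1}^r\Big[-\frac{\beta_{ij}}{2J},\frac{\beta_{ij}}{2J}\Big]\bigg)
\]
are pairwise disjoint.
\end{lemma}
\begin{proof}
Choose a large integer $S$ and odd integers $s_{ij}>S\beta_{ij}$ such that $\Sigma=\sum_i\prod_js_{ij}$ is less than $S^r/2$. Choose $\eta\in(0,1)$ with
\begin{equation}
(1-\eta)^3S^r>2(1+\eta)\Sigma.   \label{eqn:eta}
\end{equation}
A \emph{brick of type $i$} is a product of integer intervals of sizes $s_{i1},\dots,s_{ir}$. Since these sizes are odd, its centre is a lattice point.

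Let $R$ be a large odd integer and put $Q=\{-\frac{R-1}2,\dots,\frac{R-1}2\}^r$. Cut $Q$ into $r$ slabs whose volumes are approximately proportional to those of the bricks, and fill the $i$-th slab with a grid of bricks of type $i$. Discarding surplus bricks, we obtain an arrangement of disjoint bricks in $Q$ with exactly $\omega R^r$ of each type, where $\omega\ge(1-\eta)/\Sigma$. We also take $R$ so large that the points within distance $\max s_{ij}$ of the boundary form a proportion less than $\eta/(2r)$ of $Q$.

Let $J$ be a multiple of $R$ and put $Y=V\times(\Z/SJ\Z)^r$. In the rest of the proof, $o(1)$ refers to $J\to\infty$ and is uniform in $V$. Partition $Y$ into the \emph{cells} $\{v\}\times(Rz+Q)$. Negation permutes the cells. Those that it fixes contain a proportion $o(1)$ of $Y$ and are left empty, and the others fall into pairs. Independently for each pair, place in one of its cells a uniformly random translate modulo $R$ of our arrangement, and place the negative of this translate in the other cell. Let $Z_i=-Z_i$ be the resulting set of centres of type $i$. Each point of a nonempty cell lies in $Z_i$ with probability $\omega$. Call a point of such a cell \emph{interior} if its distance from the boundary of the cell exceeds $\max s_{ij}$. A brick with an interior centre does not wrap around its cell.

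Let $\alpha$ be uniformly distributed in $Y^m$ and write $y_i=a_i\cdot\alpha$. By Lemma~\ref{lem:uniform}, each $y_i$ is uniformly distributed. Moreover, given $y_i$, each $y_j$ with $j\ne i$ is uniformly distributed in a coset of a subgroup of order at least $cJ^r$, where $c>0$ depends only on $a_1,\dots,a_r$. Hence, with probability $1-o(1)$, the points $y_1,\dots,y_r$ lie in distinct pairs of nonempty cells. The same holds for the $2r-1$ points arising from two copies of $\alpha$ that have the same $y_i$ and are independent given $y_i$.

For a fixed choice of the translates, define
\[
d_i(y)=\Pr\nolimits_\alpha\big(y_j\in Z_j\text{ for all $j\ne i$}\;\big|\;y_i=y\big),
\]
and note that $d_i(-y)=d_i(y)$. Since different pairs of cells are independent, averaging over the translates and over $y\in Y$ gives
\[
\EE\big[\1_{Z_i}(y)\,d_i(y)^t\big]=\omega^{1+t(r-1)}+o(1)\quad\text{for $t\in\{0,1,2\}$}.
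\]
It follows that $\EE[\1_{Z_i}(y)(d_i(y)-\omega^{r-1})^2]=o(1)$. By Chebyshev's inequality, the event that $y_i\in Z_i$ and $d_i(y_i)>(1+\eta)\omega^{r-1}$ has probability $o(1)$. On the other hand, the probability that $y_i$ is an interior point of $Z_i$ for every $i$ is at least $(1-\eta/2-o(1))\omega^r$.

Call $\alpha$ \emph{good} if, for every $i$, the point $y_i$ is an interior point of $Z_i$ with $d_i(y_i)\le(1+\eta)\omega^{r-1}$. For large $J$, we can therefore fix the translates so that $\alpha$ is good with probability at least $(1-\eta)\omega^r$.

Form a hypergraph whose vertices are the pairs $\{y,-y\}$ of centres. Each good $\alpha$ gives the edge $\{\{\pm y_1\},\dots,\{\pm y_r\}\}$, to which we assign the weight
\[
\frac{1}{2(1+\eta)\,\omega^{r-1}\abs{Y}^{m-1}}.
\]
The bound on $d_i$ shows that the weight through a vertex is at most $1$. The weight through two distinct vertices is $O(J^{-r})$, and the total weight is at least $(1-\eta)\omega\abs{Y}/(2(1+\eta))$. By Lemma~\ref{lem:matching} and~\eqref{eqn:eta}, for large $J$ there are at least
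\[
\frac{(1-\eta)^2\omega\abs{Y}}{2(1+\eta)}\ge\frac{(1-\eta)^3S^r}{2(1+\eta)\Sigma}\,\abs{V}J^r>H
\]
pairwise disjoint edges. Take $H$ of the corresponding $\alpha$ and embed $Y$ in $V\times\T^r$ by dividing the last $r$ coordinates by $SJ$. The bricks centred at the points $\pm a_i\cdot\alpha_h$ are pairwise disjoint. Since $\beta_{ij}/J<s_{ij}/(SJ)$, so are the boxes in the statement.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:relaxed} for large exponent]
Take $\Phi$ and $b_1,\dots,b_r$ from Lemma~\ref{lem:torus}. Fix $J$ as in Lemma~\ref{lem:boxes} for $\beta_{ij}=\abs{a_i\cdot b_j}$, with $J>2\max\beta_{ij}$. Fix a function $g$ as in Lemma~\ref{lem:chirp} with $(\int g^2)^r\ge1-\delta/3$. None of these choices depends on $G$.

Let $C_1,C_2,U$ be as in Lemma~\ref{lem:subgroup} and put $C=C_1\times C_2$, so that $N=\abs{C}\,\abs{U}^2$. There are multiples $L_1,\dots,L_r$ of $J$, all tending to infinity, and a homomorphism $\iota:\Z^r\to C$ such that $\iota$ is injective on $\prod_j\{0,\dots,L_j-1\}$ and
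\[
(1-o(1))\abs{C}\le L_1\cdots L_r\le\abs{C}.
\]
Indeed, if $C_2$ is trivial, let each $L_j$ be the largest multiple of $J$ not exceeding $\abs{C_1}^{1/r}$, and let $\iota$ read its argument as a string of digits. Otherwise, do the same with $r-1$ coordinates for $C_1$ and with one coordinate for $C_2$.

Put $M_j=L_j/J$ and $B=\{n\in\Z^r:\abs{n_j}<M_j/2\text{ for all $j$}\}$. The set $\prod_j\{0,\dots,L_j-1\}$ contains $J^r$ disjoint translates of $B$, and $C\times U$ has $\abs{U}$ cosets in $G$. Hence there are $x_1,\dots,x_H\in G$, where $H=\abs{U}J^r$, such that the elements
\[
x_h+u+\iota(n)\qquad(1\le h\le H,\;u\in U,\;n\in B)
\]
are distinct. Apply Lemma~\ref{lem:boxes} with $V=U^*$. Since $U^*\times\T^r=(U\times\Z^r)^*$, each $\alpha_h$ is a homomorphism from $U\times\Z^r$ to $\T^m$. Define
\[
X(x_h+u+\iota(n))=\Phi\bigg(\alpha_h(u,n)+\sum_{j=1}^r\frac{n_j^2}{2L_j}\,b_j\bigg)\prod_{j=1}^rg\Big(\frac{n_j}{M_j}\Big),
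\]
and let $X$ vanish elsewhere. Since $I$ is an interval containing $0$, the function $X$ takes values in $I$.

Let $\chi$ be a character of $G$, and let $(\psi,\theta)\in U^*\times\T^r$ correspond to the character $(u,n)\mapsto\chi(u+\iota(n))$. Write $a\cdot\alpha_h=(\psi_{h,a},\theta_{h,a})$. Expanding $\Phi$, we express $\widehat X(\chi)$ as a sum of terms indexed by the pairs $(h,a)$. The term for $(h,a)$ vanishes unless $\psi_{h,a}=\psi$, in which case its magnitude is
\[
\abs{\phi_a}\,\abs{U}\prod_{j=1}^r\,\biggabs{\sum_{n\in\Z}g\Big(\frac{n}{M_j}\Big)\,\ex\Big(\frac{a\cdot b_j}{J}\cdot\frac{n^2}{2M_j}-(\theta-\theta_{h,a})_j\,n\Big)}.
\]
Let $\mathcal B_{h,a}$ be the box of Lemma~\ref{lem:boxes} centred at $a\cdot\alpha_h$. By Lemma~\ref{lem:chirp} and Lemma~\ref{lem:torus}~(iii), this magnitude is at most
\[
\abs{\phi_a}\,\abs{U}\sqrt{\frac{L_1\cdots L_r}{\Delta_a}}\,\big(\1_{\mathcal B_{h,a}}(\psi,\theta)+o(1)\big)\le\sqrt{(1+\delta/2)\sigma N}\,\big(\1_{\mathcal B_{h,a}}(\psi,\theta)+o(1)\big),
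\]
uniformly in $h$, $a$, and $\chi$. The boxes are pairwise disjoint, so at most one of them contains $(\psi,\theta)$. For the same reason, at most $J^r/\min_a\Delta_a$ of them lie in $\{\psi\}\times\T^r$. Thus the number of nonzero terms is bounded independently of $G$, and we conclude that
\[
\max_\chi\,\abs{\widehat X(\chi)}^2\le(1+\delta/2+o(1))\sigma N.
\]

It remains to estimate $\sum_xX(x)^2$. Fix $h$ and expand the square as a sum over $a,a'\in A$. The terms with $a=a'$ contribute
\[
(1+o(1))\,\abs{U}\,M_1\cdots M_r\,\norm{\Phi}_2^2\,\Big(\int g^2\Big)^r.
\]
If $a\ne a'$, then $0<\abs{(a-a')\cdot b_1}/J<1$ by Lemma~\ref{lem:torus}~(iv) and the choice of $J$. Lemma~\ref{lem:chirp}, applied to $g^2$, then shows that the sum over $n_1$ is $O(\sqrt{M_1})$. Bounding the other sums trivially, we see that these terms contribute $o(\abs{U}M_1\cdots M_r)$, uniformly in $h$. Summing over the $\abs{U}J^r$ values of $h$ gives
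\[
\sum_{x\in G}X(x)^2\ge\big((1-\delta/3)^2-o(1)\big)\,\sigma N.
\]
This proves~\eqref{eqn:relaxed} for large $N$, and completes the proofs of Proposition~\ref{pro:relaxed} and Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BetJunLen1999}
T.~Beth, D.~Jungnickel, and H.~Lenz, \emph{Design theory}, 2nd ed., Cambridge University Press, 1999.

\bibitem{BomBou2009}
E.~Bombieri and J.~Bourgain, \emph{On Kahane's ultraflat polynomials}, J. Eur. Math. Soc. \textbf{11} (2009), 627--703.

\bibitem{DavJed1997}
J.~A. Davis and J.~Jedwab, \emph{A unifying construction for difference sets}, J. Combin. Theory Ser. A \textbf{80} (1997), 13--78.

\bibitem{Dil1985}
J.~F. Dillon, \emph{Variations on a scheme of McFarland for noncyclic difference sets}, J. Combin. Theory Ser. A \textbf{40} (1985), 9--21.

\bibitem{FraRod1985}
P.~Frankl and V.~R\"odl, \emph{Near perfect coverings in graphs and hypergraphs}, European J. Combin. \textbf{6} (1985), 317--326.

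\bibitem{GunSch2017}
C.~G\"unther and K.-U. Schmidt, \emph{Merit factors of polynomials derived from difference sets}, J. Combin. Theory Ser. A \textbf{145} (2017), 340--363.

\bibitem{JedKatSch2013}
J.~Jedwab, D.~J. Katz, and K.-U. Schmidt, \emph{Littlewood polynomials with small $L^4$ norm}, Adv. Math. \textbf{241} (2013), 127--136.

\bibitem{JenJenHoh1991}
J.~M. Jensen, H.~E. Jensen, and T.~H{\o}holdt, \emph{The merit factor of binary sequences related to difference sets}, IEEE Trans. Inform. Theory \textbf{37} (1991), 617--626.

\bibitem{Kah1996}
J.~Kahn, \emph{A linear programming perspective on the Frankl-R\"odl-Pippenger theorem}, Random Structures Algorithms \textbf{8} (1996), 149--157.

\bibitem{LovSpeVes1986}
L.~Lov\'asz, J.~Spencer, and K.~Vesztergombi, \emph{Discrepancy of set-systems and matrices}, European J. Combin. \textbf{7} (1986), 151--160.

\bibitem{McF1973}
R.~L. McFarland, \emph{A family of difference sets in non-cyclic groups}, J. Combin. Theory Ser. A \textbf{15} (1973), 1--10.

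\bibitem{OAImax}
OpenAI, \emph{Asymptotically minimal maxima of real Littlewood polynomials}, preprint, 23 September 2026, github.com/openai/math.

\bibitem{OAIcirc}
OpenAI, \emph{The circulant Hadamard conjecture}, preprint, 23 September 2026, github.com/openai/math.

\bibitem{OAIultra}
OpenAI, \emph{Ultraflat real Littlewood polynomials}, preprint, 5 October 2026, github.com/openai/math.

\bibitem{PatWie1983}
N.~J. Patterson and D.~H. Wiedemann, \emph{The covering radius of the $(2^{15},16)$ Reed-Muller code is at least $16276$}, IEEE Trans. Inform. Theory \textbf{29} (1983), 354--356.

\bibitem{Rod1985}
V.~R\"odl, \emph{On a packing and covering problem}, European J. Combin. \textbf{6} (1985), 69--78.

\bibitem{Sch2019}
K.-U. Schmidt, \emph{Asymptotically optimal Boolean functions}, J. Combin. Theory Ser. A \textbf{164} (2019), 50--59.

\bibitem{Spe1985}
J.~Spencer, \emph{Six standard deviations suffice}, Trans. Amer. Math. Soc. \textbf{289} (1985), 679--706.

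\bibitem{Tur1965}
R.~J. Turyn, \emph{Character sums and difference sets}, Pacific J. Math. \textbf{15} (1965), 319--346.

\end{thebibliography}

\end{document}
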